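# Exact densest subgraphs, flows and matchings in Õ(√n) passes and Õ(n) space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic streaming algorithm that computes the exact densest subgraph of an $n$-vertex graph, and its whole dense decomposition, in $\tilde O(\sqrt n)$ passes and $\tilde O(n)$ bits of memory. The same bounds hold for directed minimum $s$–$t$ cut, minimum-cost flow and maximum-weight bipartite matching. Previously, $\tilde O(\sqrt n)$ passes required $\tilde O(n^{1.5})$ space. In $\tilde O(n)$ space, known results gave $n^{2/3+o(1)}$ passes even for unweighted bipartite matching. All our results follow from a new interior point method for $\ell_1$ regression that remembers only polylogarithmically many of its past iterates.

## 1. Introduction

Nguyen and Ene [NE24] pursue two goals for the densest subgraph problem. One is convergence in $\log(1/\varepsilon)$, so that exact solutions become affordable. The other is to handle graphs that must be streamed. They reach these goals with different algorithms. Their linearly convergent method makes $\tilde O(n)$ sweeps over the edges and stores a variable for each edge.

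The known low-memory algorithms are approximate [BKV12]. For example, one pass and $\tilde O(n/\varepsilon^2)$ space give a $(1+\varepsilon)$-approximation [MTVV15, EHW15]. We know of no exact algorithm for dense graphs that uses $\tilde O(n)$ space and $n^{1-\Omega(1)}$ passes.

We achieve both goals at once, and do so for flow problems in general. We use the standard multi-pass model. The input arrives in arbitrary order, and we count passes and bits of memory. Local computation must fit in the memory, but its running time is not charged.

**Theorem 1.** Let an $n$-vertex graph be given as a stream of $\mathrm{poly}(n)$ edges, with integer weights, capacities, costs and demands bounded by $\mathrm{poly}(n)$. Each of the following can be computed exactly and deterministically in $\tilde O(\sqrt n)$ passes with $\tilde O(n)$ bits:

1. a densest subgraph, and the entire dense decomposition, for nonnegative edge weights;
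2. a minimum $s$–$t$ cut in a directed graph;
3. an integral minimum-cost flow, and hence a maximum flow, written to a write-only output during the last pass;
4. a maximum-weight bipartite matching.

The best previous bounds known to us are below. Here $m$ is the number of edges.

| Problem | Passes | Space | Source |
|---|---|---|---|
| Minimum-cost flow; densest subgraph via [Gol84] | $\tilde O(\sqrt n)$ | $\tilde O(n^{1.5})$ | van den Brand, Song, Weng [BSW26] |
| Weighted bipartite matching | $\tilde O(\sqrt m)$ | $\tilde O(n)$ | Liu, Song, Zhang, Zhang, Zhou [LSZ+20] |
| Unweighted bipartite matching | $n^{3/4+o(1)}$ | $\tilde O(n)$ | Assadi, Jambulapati, Jin, Sidford, Tian [AJJ+22] |
| Unweighted bipartite matching | $n^{2/3+o(1)}$ | $\tilde O(n)$ | [AJJ+22] combined with [HLMT26] |
| **All of the above** | $\tilde O(\sqrt n)$ | $\tilde O(n)$ | **Theorem 1** |

The fourth line follows by computing a $(1-\varepsilon)$-approximation in $\tilde O(1/\varepsilon)$ passes [AJJ+22]. One then finds the remaining $\varepsilon n$ augmenting paths with the $n^{1/3+o(1)}$-pass reachability algorithm of Hoppenworth, Li, Mahabadi and Tarnawski [HLMT26].

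Theorem 1 is a consequence of a result about general sparse matrices.

**Theorem 2.** Let $(a_i,b_i)\in\mathbb Z^d\times\mathbb Z$, $i=1,\dots,m$, be a stream of rows with entries of magnitude at most $U$. Suppose each $a_i$ has at most $\zeta$ nonzero entries and $A^\top A\succeq I$. Let $\mathrm{OPT}=\min_x\|Ax-b\|_1$ and $0<\varepsilon\le1/2$. There is a deterministic algorithm that uses
$$\sqrt d\cdot\mathrm{polylog}(mU/\varepsilon)\ \text{passes}\qquad\text{and}\qquad \zeta d\cdot\mathrm{polylog}(mU/\varepsilon)\ \text{bits},$$
and returns $x$ with $\|Ax-b\|_1\le \mathrm{OPT}+\varepsilon$.

Moreover, there is $y\in[-1,1]^m$ with $A^\top y=0$ and $-b^\top y\ge\mathrm{OPT}-\varepsilon$, such that $y_i$ can be computed to within $\varepsilon$ from row $i$ and the final memory.

Theorem 2 also solves linear programs with sparse constraints to high accuracy (Section 6). For linear programs, [LSZ+20] obtained $\tilde O(\sqrt d)$ passes with $\tilde O(d^2)$ space.

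### The idea

Interior point methods with $\tilde O(\sqrt d)$ iterations were introduced by Lee and Sidford [LS19]. They give each row a weight that tracks a leverage score, and they control the tracking error with a soft-max potential. The state of a row then depends on the entire history of the run. The algorithm of [BSW26] stores $\tilde O(n)$ words per iteration and replays this history for each edge, which costs $\tilde O(n^{1.5})$ space.

We keep the weighted central path, the soft-max potential and the replay. We add two ideas.

**Weights are running maxima.** The weight of a row is a soft maximum, over time, of a target value that can be read from an $\tilde O(d)$-size snapshot. We never deliberately reduce a weight. Even so, the total weight stays $\tilde O(d)$ and the path has length $\tilde O(\sqrt d)$.

**A running maximum can be thinned out.** Cut a stretch of history into $K$ cells and keep one snapshot per cell. The maximum in each coordinate changes by at most that coordinate's largest movement within a single cell. In Euclidean norm, the weights therefore move by about $\sqrt K$ cell lengths, whereas the stretch itself is $K$ cells long.

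Forgetting does move the path, and that creates more history to forget. But this feedback is damped by a factor of about $1/\sqrt K$, so a polylogarithmic $K$ suffices. The storage pattern resembles an exponential histogram [DGIM02], and the analysis is a small-gain argument in the sense of control theory.

## 2. Conventions

Rows with $a_i=0$ are constants, and we ignore them. Let $L\ge\ln(mU/\varepsilon)$ be an integer that is at least a sufficiently large absolute constant, and let $N=e^L$. Note that $d\le m\le N$. All constants in $O(\cdot)$ are absolute. Set
$$\alpha=L^{-3},\quad \delta=L^{-4},\quad k=L^6,\quad B=L^{21},\quad \eta=L^{-25},\quad K=L^{114},$$
$$\Lambda=20L,\qquad J=8L,\qquad h=2^{-J}\le N^{-5}.$$
We have not optimized these exponents. We write $M\approx_\eta G$ if $(1-\eta)G\preceq M\preceq(1+\eta)G$, and $\|z\|_G=\sqrt{z^\top Gz}$.

The proof of Theorem 2 uses one external theorem, due to Batson, Spielman and Srivastava [BSS12]. It says that every sum $G=\sum_i c_ia_ia_i^\top$ with $c_i\ge0$ has a nonnegative reweighting $M\approx_{\eta'}G$ with $O(d/\eta'^2)$ nonzero terms. We need its standard streaming consequence.

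**Fact.** Suppose $c_i>0$ can be computed from row $i$ and the memory, and $N^{-O(1)}I\preceq G\preceq N^{O(1)}I$. Then one deterministic pass with $\zeta dL^{O(1)}$ additional bits yields $M\approx_{\eta/2}G$ with $dL^{O(1)}$ terms.

*Proof.* Merge and reduce along a binary tree, with $\eta'=\eta/(10L)$ at each level. Allow each reduction an additional error $\pm N^{-C}I$, which is harmless for a large constant $C$. With this slack, a valid reweighting with $O(L)$-bit coefficients exists. It can be verified on a net of unit vectors with $O(L)$-bit coordinates. Exhaustive search therefore finds one within the stated memory. ∎

## 3. Weighted centers

Time $t$ runs over $[0,1]$. The smoothing parameter is $\mu(t)=N^{10}e^{-\Lambda t}$, so $\mu(1)=N^{-10}$. Each row has a weight $w_i(t)>0$. Write
$$v_i=\sqrt{w_i},\qquad W=\sum_iw_i .$$

The **center** $x(t)$ is the minimizer of the strictly convex, coercive function
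$$\Phi(x)=\sum_i\int_0^{a_i^\top x-b_i}\arctan\frac{z}{\mu w_i}\,dz .$$
This smoothing is dual to the trigonometric barrier of [LS19]. At the center, let $r_i=a_i^\top x-b_i$. Define polar coordinates $s_i>0$ and $|\theta_i|<\pi/2$ by
$$r_i=s_i\sin\theta_i,\qquad \mu w_i=s_i\cos\theta_i .$$
The optimality condition is
$$\sum_i\theta_ia_i=0. \tag{1}$$
Define
$$H=\frac{\nabla^2\Phi}{\mu}=\sum_i\frac{w_i}{s_i^2}a_ia_i^\top,\qquad R_i=a_i^\top H^{-1}a_i,\qquad \sigma_i=\frac{R_i}{s_i^2}.$$
Taking a trace gives
$$\sum_iw_i\sigma_i=d. \tag{2}$$
We will keep every $\sigma_i$ bounded, which makes the center easy to follow. We will also keep $W$ small, which makes the center nearly optimal.

**Lemma 3.** The vector $y=2\theta/\pi$ satisfies $A^\top y=0$, $\|y\|_\infty\le1$, and
$$\|r\|_1-\mu W\le-b^\top y\le\mathrm{OPT}.$$

*Proof.* By (1), $-b^\top y=y^\top(Ax'-b)\le\|Ax'-b\|_1$ for every $x'$. For the other inequality, use $-b^\top y=y^\top r$ and
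$$|r_i|-y_ir_i=\tfrac2\pi|r_i|\arctan(\mu w_i/|r_i|)\le\mu w_i.\qquad∎$$

### How the center moves

A dot denotes a time derivative. Our weights will be continuous and piecewise smooth, so the center is too. Statements about derivatives are meant almost everywhere. Put
$$\omega_i=\dot w_i/w_i,\qquad \rho_i=\dot s_i/s_i,\qquad \varphi_i=\dot\theta_i,\qquad \chi_i=\dot R_i/R_i .$$
For vectors indexed by rows, products are coordinatewise, $\langle z,z'\rangle=\sum_iw_iz_iz_i'$, and $\|z\|^2=\langle z,z\rangle$. The ordinary Euclidean norm is $\|\cdot\|_2$. The **speed** $S\ge0$ is defined by
$$S^2=\|\omega\|^2+\Lambda^2W=\sum_i\left(4\dot v_i^2+\Lambda^2v_i^2\right).$$

**Lemma 4.** Suppose $\sigma_i\le3/2$ for all $i$, and let $X=H^{-1/2}\dot HH^{-1/2}$.

(a) Each of $\|\rho\|$, $\|\varphi\|$, $\|\dot x\|_H$, $\|X\|_F$, $\|\sqrt\sigma\chi\|$ and $\max_i|\chi_i|$ is $O(S)$.

(b) $\langle\omega,\sigma\chi-2\rho\rangle\le-\frac14\|\sqrt\sigma\chi\|^2+3\Lambda\sqrt W\,S$.

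Since $\dot\sigma_i/\sigma_i=\chi_i-2\rho_i$, part (b) describes a negative feedback. Apart from the effect of $\mu$, raising the weights of rows with $\sigma_i\approx1$ does not raise their $\sigma_i$ on average.

*Proof.* Differentiating the polar coordinates gives
$$\omega_i-\Lambda=\rho_i-\varphi_i\tan\theta_i,\qquad \dot r_i=s_i(\rho_i\sin\theta_i+\varphi_i\cos\theta_i).$$
Hence $\varphi_i\dot r_i=\mu w_i\big(\rho_i(\rho_i-\omega_i+\Lambda)+\varphi_i^2\big)$. By (1), $\sum_i\varphi_i\dot r_i=(\sum_i\varphi_ia_i)^\top\dot x=0$. Therefore
$$\|\rho\|^2+\|\varphi\|^2=\langle\rho,\omega-\Lambda\mathbf 1\rangle. \tag{3}$$
It follows that $\|\dot x\|_H^2=\|\dot r/s\|^2\le\|\rho\|^2+\|\varphi\|^2\le\|\omega-\Lambda\mathbf 1\|^2\le2S^2$.

The unit vectors $\nu_i=H^{-1/2}a_i/\sqrt{R_i}$ satisfy
$$\sum_iw_i\sigma_i\nu_i\nu_i^\top=I,\qquad X=\sum_iw_i\sigma_i(\omega_i-2\rho_i)\nu_i\nu_i^\top,\qquad \chi_i=-\nu_i^\top X\nu_i .$$
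Since $\chi_i^2\le\nu_i^\top X^2\nu_i$, these identities give
$$\|\sqrt\sigma\chi\|^2\le\|X\|_F^2=-\langle\sigma\chi,\omega-2\rho\rangle. \tag{4}$$
By Cauchy–Schwarz, $\|X\|_F\le\|\sqrt\sigma(\omega-2\rho)\|=O(S)$. This proves (a).

For (b), use (4), the inequality $2cc'\le\frac34c^2+\frac43c'^2$, and $\sigma\le3/2$:
$$\langle\omega,\sigma\chi\rangle\le-\|\sqrt\sigma\chi\|^2+2\|\sqrt\sigma\chi\|\,\|\sqrt\sigma\rho\|\le-\tfrac14\|\sqrt\sigma\chi\|^2+2\|\rho\|^2 .$$
By (3), $-2\langle\omega,\rho\rangle\le-2\|\rho\|^2+2\Lambda\sqrt W\|\rho\|$. Add the two bounds. ∎

### Targets

For $R,\mu>0$, let $\mathcal T(r,R,\mu)$ be the unique $T>0$ with
$$T^\alpha(r^2+\mu^2T^2)=R. \tag{5}$$
The **target** of row $i$ is $T_i=\mathcal T(r_i,R_i,\mu)$. Put
$$q_i=T_i/w_i,\qquad p_i=q_i^k,\qquad D_i=\sin^2\theta_i+q_i^2\cos^2\theta_i .$$
Dividing (5) by $s_i^2$ gives
$$\sigma_i=T_i^\alpha D_i. \tag{6}$$
The logarithmic derivative of (6) is
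$$\Big(\alpha+\frac{2q_i^2\cos^2\theta_i}{D_i}\Big)\frac{\dot q_i}{q_i}=\chi_i-2\rho_i-\alpha\omega_i-(1-q_i^2)\frac{2\sin\theta_i\cos\theta_i}{D_i}\varphi_i . \tag{7}$$
We have $D_i\ge2q_i|\sin\theta_i\cos\theta_i|$. So whenever $q_i\le\sqrt2$,
$$|\dot q_i/q_i|\le\alpha^{-1}\big(|\chi_i|+2|\rho_i|+|\omega_i|+|\varphi_i|/q_i\big). \tag{8}$$

With unlimited memory we would set $w_i(t)^k=w_i(0)^k+k\int_0^tT_i(u)^k\,du$. This is the soft running maximum, and it is equivalent to $\omega=p$. The algorithm uses a compressed version of this rule.

## 4. The algorithm

### Initial weights

**Lemma 5.** In $O(L)$ passes and $\zeta dL^{O(1)}$ bits, we can store weights $w_i(0)\ge1/m$, each computable from its row, such that at time $0$
$$W\le12d,\qquad \sigma_i\le\tfrac12,\qquad q_i\le1,\qquad \|x\|_H\le\eta .$$

*Proof.* We use the Lewis weight iteration of Cohen and Peng [CP15]. For $z>0$, let $G(z)=\sum_ia_ia_i^\top/z_i$ and $\tau_i(z)=(a_i^\top G(z)^{-1}a_i)^{1/2}$. Start with $z^0=\mathbf 1$. Compute $M_j\approx_\eta G(z^j)$ by the Fact, and set
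$$z_i^{j+1}=\max\{1/m,\ (a_i^\top M_j^{-1}a_i)^{1/2}\}.$$

The map $\log z\mapsto\log\tau(z)$ is $\frac12$-Lipschitz in $\ell_\infty$. Thus $c_j=\|\log z^{j+1}-\log z^j\|_\infty$ satisfies $c_0\le L+1$ and $c_j\le c_{j-1}/2+O(\eta)$. After $L$ rounds, each $z_i$ is within a factor $1.1$ of $\max\{1/m,\tau_i(z)\}$. Since $\sum_i\tau_i(z)^2/z_i=d$, we get $\sum_iz_i\le1.1+1.21d\le3d$.

Set $w(0)=4z$. Then $\tau_i(w)^2=4\tau_i(z)^2\le w_i^2/3$.

At time $0$ we have $\Phi(x)\le\Phi(0)\le\sum_ib_i^2/(\mu w_i)\le N^{-8}$. The $i$-th term of $\Phi(x)$ is at least $\frac13\min\{r_i^2/(\mu w_i),|r_i|\}$, and $\mu w_i\ge N^9$. Hence $\sum_ir_i^2/(\mu w_i)\le3N^{-8}$.

Consequently $s_i=(1+O(N^{-17}))\mu w_i$, and so $\sigma_i=(1\pm O(N^{-17}))\tau_i(w)^2/w_i^2\le\frac12$. Also $\|x\|_H^2\le\sum_i(r_i+b_i)^2/(\mu^2w_i)=O(N^{-18})$. Finally, $q_i\ge1$ would give $\sigma_i\ge m^{-\alpha}>\frac12$ by (6). ∎

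### Snapshots

Time is divided into **epochs** $[t_\ell,t_{\ell+1})$, where $t_0=0$ and all endpoints are multiples of $h$. At the start of each epoch we compute a **snapshot** $(\bar x,M,t_\ell)$. Here $M$ is a weighted sum of $dL^{O(1)}$ terms $a_ia_i^\top$. The snapshot is **accurate** if
$$\|\bar x-x(t_\ell)\|_{H(t_\ell)}\le\eta\qquad\text{and}\qquad M\approx_\eta H(t_\ell).$$
It is *in force* throughout its epoch, where it defines
$$g_i(t)=\mathcal T\big(a_i^\top\bar x-b_i,\ a_i^\top M^{-1}a_i,\ \mu(t_\ell)\big)^{1/2}.$$
Thus $g_i$ is a piecewise constant estimate of $\sqrt{T_i}$.

### Weights with fading memory

Let $h_j=2^jh$, and let $\lfloor u\rfloor_j$ be $u$ rounded down to a multiple of $h_j$. For $u\le t$, define $\hat g_i(u,t)$, the value of $g_i(u)$ *as remembered at time $t$*, as follows.

- If $t-u\le Kh_0$, then $\hat g_i(u,t)=g_i(u)$, which equals $g_i(\lfloor u\rfloor_0)$.
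- If $t-u=(1+\lambda)Kh_j$ with $0\le\lambda\le1$ and $0\le j<J$, then
$$\hat g_i(u,t)=(1-\lambda)\,g_i(\lfloor u\rfloor_j)+\lambda\, g_i(\lfloor u\rfloor_{j+1}).$$

This function is continuous in $t$. The weights are
$$w_i(t)^k=w_i(0)^k+k\int_0^t\hat g_i(u,t)^{2k}\,du. \tag{9}$$
In particular $w_i(t)\ge1/m$ and $W\ge1$. Between consecutive multiples of $h$, the right side of (9) is a polynomial in $t$ of degree at most $2k+1$.

Let $I_j(t)=[t-3Kh_j,\,t]\cap[0,t]$. Evaluating (9) requires only the snapshots in force at the multiples of $h_j$ in $I_j(t)$, for $0\le j<J$. We keep these $O(KJ)$ snapshots and discard the rest. The windows only move forward, so a discarded snapshot is never needed again.

### Length of an epoch

Let $\Delta$ be the largest multiple of $h$ that is at most $\eta/\sqrt d$. After taking the snapshot at $t_\ell$, choose a multiple $t_{\ell+1}$ of $h$ in $(t_\ell,\min\{1,t_\ell+\Delta\}]$ such that
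$$\int_{t_\ell}^{t_{\ell+1}-h}S^2\le2\eta\sqrt d, \tag{10}$$
and such that
$$\int_{t_\ell}^{t_{\ell+1}}S^2\ge\eta\sqrt d\qquad\text{or}\qquad t_{\ell+1}=\min\{1,t_\ell+\Delta\}. \tag{11}$$

To find it, continue (9) with the current snapshot in force. Then $\int S^2$ is a sum over rows of quantities determined by the row and the memory. One pass computes it to within $\eta/2$ for any proposed endpoint. Binary search against the threshold $\frac32\eta\sqrt d$ finds $t_{\ell+1}$ in $O(L)$ passes.

We then compute the next snapshot by Newton-type steps from the old one, as described in Section 5.4. The algorithm stops at time $1$.

## 5. Analysis

Call a time $\bar t$ **good** if all snapshots taken before $\bar t$ are accurate and the following hold.

- **(G1)** $p_i(t)\le N^3$ for all $i$ and all $t\le\bar t$.
- **(G2)** $W(t)\le L^9d$ for all $t\le\bar t$.
- **(G3)** The integral of $S$ over the part of any one epoch before $\bar t$ is at most $2\eta$.

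We will show that at a good time all three inequalities are strict. Continuity then lets us extend the good interval. In Lemmas 6–9, $\bar t$ is good and $t\le\bar t$.

Call row $i$ **active** if $q_i\ge1-\delta$. An inactive row has $p_i\le q_i^{k-1}\le2e^{-L^2}$, which is smaller than any fixed power of $1/N$.

**Lemma 6.**

(a) All rows have $q_i\le1+\delta$ and $\sigma_i\le3/2$. Active rows have $\sigma_i=1\pm O(L^{-2})$, and their total weight is at most $2d$.

(b) For $1\le\lambda\le B$, let $Z^\lambda_i=\max\{\sqrt{T_i},\,v_i/\lambda\}$. Then $\|\dot Z^\lambda\|_2=O(\lambda^2S/\alpha)$.

(c) Suppose $t_\ell<\bar t$ and $t\in[t_\ell,t_{\ell+1}]$. The snapshot taken at $t_\ell$ satisfies $\|\bar x-x(t)\|_{H(t)}=O(\eta)$. While it is in force,
$$g_i^2=(1\pm O(\eta/\alpha))\,T_i,\qquad\text{and hence}\qquad |g_i-\sqrt{T_i}|\le v_i/B .$$

*Proof.* (a) By (G1), $q_i\le e^{3L/k}\le1+\delta$. Since $N^{-1}\le w_i\le N^2$, we have $w_i^\alpha=1\pm O(L^{-2})$. The number $D_i$ lies between $1$ and $q_i^2$. The claims now follow from (6) and (2).

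(b) We have $Z_i^\lambda=v_i\max\{\sqrt{q_i},1/\lambda\}$, so
$$|\dot Z^\lambda_i|\le v_i\big(|\omega_i|+\mathbf 1[q_i\ge\lambda^{-2}]\,|\dot q_i/q_i|\big).$$
If $q_i\ge\lambda^{-2}$, then $\sigma_i\ge\lambda^{-4}/2$ by (6), and so $|\chi_i|\le2\lambda^2\sqrt{\sigma_i}\,|\chi_i|$. Apply (8) and Lemma 4(a).

(c) By (G3) and Lemma 4(a), within the epoch $H$ changes by a factor $1\pm O(\eta)$ and the center moves by $O(\eta)$ in the $H$-norm. Since $S\ge\Lambda$, the parameter $\mu$ also changes by a factor $1\pm O(\eta)$. So the three arguments of $\mathcal T$ in the definition of $g_i$ are
$$r_i\pm O(\eta)\sqrt{R_i},\qquad (1\pm O(\eta))R_i,\qquad (1\pm O(\eta))\mu .$$
Differentiating (5) shows that
$$\Big|\frac{\partial\,\mathcal T^{-\alpha/2}}{\partial r}\Big|\le\frac1{\sqrt R},\qquad \Big|\frac{\partial\log\mathcal T}{\partial\log R}\Big|\le\frac1\alpha,\qquad \Big|\frac{\partial\log\mathcal T}{\partial\log\mu}\Big|\le1 .$$
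Change $r$ first, using $T_i^{-\alpha/2}\ge1/2$, and then change $R$ and $\mu$. In total $\log\mathcal T$ changes by $O(\eta/\alpha)=O(L^{-22})$. ∎

From now on, let
$$\gamma=\omega-p .$$
This is the deviation from the ideal rule, caused by inexact snapshots and by forgetting.

### 5.1 The path is short if the deviation is small

Define the potential
$$\Psi=\sum_i\beta_iw_ip_i,\qquad \beta_i=\alpha+2\cos^2\theta_i\in[\alpha,3].$$

**Lemma 7.** $\ \dot\Psi/k\le-\frac\alpha2S^2+O(1/\alpha)\big(\Lambda^2W+\|\gamma\|^2\big)$.

*Proof.* Differentiating,
$$\dot\Psi/k=\langle p,\beta\dot q/q\rangle+\tfrac1k\langle p,\dot\beta+\beta\omega\rangle .$$
Since $|\dot\beta_i|\le2|\varphi_i|$, the second term is $O(\|p\|S/k)$.

For an active row, $q_i^2/D_i=1\pm O(\delta)$. So (7) gives
$$\beta_i\dot q_i/q_i=\chi_i-2\rho_i-\alpha\omega_i\pm O(\delta)\big(|\chi_i|+|\rho_i|+|\omega_i|+|\varphi_i|\big).$$
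For such a row we also have $\chi_i=\sigma_i\chi_i\pm O(L^{-2})\sqrt{\sigma_i}\,|\chi_i|$, by Lemma 6(a).

For every row, each of $|\chi_i|,|\rho_i|,|\omega_i|,|\varphi_i|$ is $O(\sqrt m\,S)$. By (8), the inactive rows therefore contribute at most $N^{O(1)}e^{-L^2}S\le S$ in absolute value to $\langle p,\beta\dot q/q\rangle$. The same holds for their contribution to $\langle p,\sigma\chi-2\rho-\alpha\omega\rangle$. Hence
$$\dot\Psi/k\le\langle p,\sigma\chi-2\rho-\alpha\omega\rangle+O(L^{-2})\|p\|\,\|\sqrt\sigma\chi\|+O(\delta)\|p\|S+2S .$$

Substitute $p=\omega-\gamma$ in the first term. By Lemma 4, that term is at most
$$-\tfrac14\|\sqrt\sigma\chi\|^2-\alpha\|\omega\|^2+O\big(\Lambda\sqrt W+\|\gamma\|\big)S .$$
The second term is at most $\frac14\|\sqrt\sigma\chi\|^2+O(L^{-4})\|p\|^2$. Now use $\|p\|\le S+\|\gamma\|$, $\|\omega\|^2=S^2-\Lambda^2W$ and $\Lambda\sqrt W\ge1$ to obtain
$$\dot\Psi/k\le-\alpha S^2+\alpha\Lambda^2W+O(L^{-4})\big(S^2+\|\gamma\|^2\big)+O\big(\Lambda\sqrt W+\|\gamma\|\big)S .$$
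Since $\alpha=L^{-3}$, the lemma follows from the AM–GM inequality. ∎

### 5.2 The deviation is small compared with the path

**Lemma 8.** Let $\Gamma=S^2+\|p\|^2$. Then
$$\|\gamma(t)\|^2\le O(L^{-11})\Big(\Gamma(t)+\sum_{j=0}^{J-1}\frac1{Kh_j}\int_{I_j(t)}\Gamma(u)\,du\Big).$$

*Proof.* Fix $t$, and put $\kappa_i(u)=(\hat g_i(u,t)/v_i(t))^{2k-1}$. By (9) and Hölder's inequality,
$$\int_0^t\kappa_i(u)\,du\le1 .$$
Differentiating (9) gives
$$v_i\gamma_i=v_i\big((g_i/v_i)^{2k}-p_i\big)+2k\sum_jF_{ij}, \tag{12}$$
where
$$F_{ij}=\frac1{Kh_j}\int_{I_j'}\kappa_i(u)\big(g_i(\lfloor u\rfloor_{j+1})-g_i(\lfloor u\rfloor_j)\big)\,du$$
and $I'_j=[t-2Kh_j,\,t-Kh_j]\cap[0,t]$. By Lemma 6(c), the first term of (12) has Euclidean norm $O(k\eta/\alpha)\|p\|=O(L^{-16})\|p\|$.

Fix $j$ and write $I=I_j(t)$. A *cell* is an interval between consecutive multiples of $h_j$. For $u\in I'_j$, the points $\lfloor u\rfloor_{j+1}$ and $\lfloor u\rfloor_j$ lie in $I$. They are either equal or the two ends of a cell.

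Let $Z=Z^B$. By Lemma 6(c), $|g_i-Z_i|\le2v_i/B$. Hence
$$Kh_j|F_{ij}|\le P_i+\frac4BQ_i, \tag{13}$$
where
$$P_i=\max_{\text{cells }C\subseteq I}\int_C|\dot Z_i|,\qquad Q_i=\Big(\max_Iv_i\Big)\int_{I_j'}\kappa_i .$$
(If $I$ contains no cell, set $P_i=0$.)

*Bounding $P$.* Bound the maximum of the squares by their sum, and apply Cauchy–Schwarz in each cell. With Lemma 6(b), this gives
$$\sum_iP_i^2\le h_j\int_I\|\dot Z\|_2^2=O(B^4/\alpha^2)\,h_j\int_I\Gamma. \tag{14}$$
The factor here is the cell length $h_j$ rather than the window length $3Kh_j$. This is the saving described in the introduction.

*Bounding $Q$.* Let $Y=Z^1$, so that $Y_i=v_i\max\{1,\sqrt{q_i}\}$. Define
$$V_i=\int_I\Big(|\dot v_i|+|\dot Y_i|+v_i(1+p_i)\Big).$$
We claim that $Q_i=O(k)V_i$. There are two cases.

If $V_i\ge v_i(t)/k$, then $Q_i\le\max_Iv_i\le v_i(t)+V_i\le(k+1)V_i$.

Otherwise, both $v_i$ and $Y_i$ vary by at most $v_i(t)/k$ on $I$. Since $Y_i\ge v_i$, each of them is constant on $I$ up to a factor $1\pm O(1/k)$. We also have $g_i\le(1+1/B)Y_i$. For $u\in I_j'$, the number $\hat g_i(u,t)$ is a convex combination of values of $g_i$ on $I$. Therefore
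$$\frac{\hat g_i(u,t)}{v_i(t)}\le(1+O(1/k))\max\{1,\sqrt{q_i(u)}\}.$$
It follows that $\kappa_i(u)=O(1+p_i(u))$, and so $Q_i=O(V_i)$. This proves the claim.

By Cauchy–Schwarz and Lemma 6(b) with $\lambda=1$,
$$\sum_iQ_i^2=O(k^2/\alpha^2)\,Kh_j\int_I\Gamma. \tag{15}$$

Combining (13)–(15),
$$\sum_iF_{ij}^2=O\Big(\frac{B^4}{K\alpha^2}+\frac{k^2}{B^2\alpha^2}\Big)\frac1{Kh_j}\int_I\Gamma=\frac{O(L^{-24})}{Kh_j}\int_I\Gamma .$$
The second term of (12) has squared Euclidean norm at most $4k^2J\sum_j\sum_iF_{ij}^2$. Since $k^2J=O(L^{13})$, the lemma follows. ∎

### 5.3 Combining the two estimates

**Lemma 9.** We have $\int_0^{\bar t}S^2=O(L^{16}d)$, and (G1)–(G3) hold with strict inequality.

*Proof.* Let
$$E=\int_0^{\bar t}S^2,\qquad E_\gamma=\int_0^{\bar t}\|\gamma\|^2,\qquad W^*=\max_{t\le\bar t}W .$$
These quantities are finite, and so is $\sup\Gamma$. The reason is that each $w_i^k$ is piecewise polynomial and bounded away from zero.

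*The deviation.* Integrate Lemma 8. A given $u$ lies in $I_j(t)$ for a set of times $t$ of measure at most $3Kh_j$. So $E_\gamma=O(L^{-10})\int_0^{\bar t}\Gamma$. Since $\Gamma\le3S^2+2\|\gamma\|^2$, we conclude that
$$E_\gamma=O(L^{-10})E .$$

*The speed.* Integrate Lemma 7, using $\Psi(0)\le3W^*$. For every $t\le\bar t$,
$$\Psi(t)+\frac{k\alpha}2\int_0^tS^2=O(k/\alpha)\big(\Lambda^2W^*+E_\gamma\big). \tag{16}$$
Thus $E=O(L^8W^*+L^6E_\gamma)$. With the previous bound, this gives
$$E=O(L^8W^*),\qquad E_\gamma=O(L^{-2}W^*).$$

*The total weight.* Active rows have total weight at most $2d$, and inactive rows have negligible $p_i$. Hence
$$\dot W=\langle\mathbf 1,p\rangle+\langle\mathbf 1,\gamma\rangle\le\sqrt{2d}\,\|p\|+1+\sqrt W\,\|\gamma\| .$$
Integrating over an interval of length at most $1$,
$$W^*\le13d+O(\sqrt{dE})+\sqrt{W^*E_\gamma}\le13d+O(L^4)\sqrt{dW^*}+O(1/L)\,W^* .$$
So $W^*=O(L^8d)$ and $E=O(L^{16}d)$. In particular (G2) is strict.

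*Condition (G1).* By (16), $\Psi\le L^{O(1)}d$. So $p_i\le\Psi/(\alpha w_i)\le L^{O(1)}N^2<N^3$.

*Condition (G3).* Lemma 8 also gives $\sup\|\gamma\|^2=O(L^{-10})\sup\Gamma$. Since $\Gamma\le3\|p\|^2+2\|\gamma\|^2+\Lambda^2W$, we get
$$\sup\Gamma=O\big(\sup(\|p\|^2+\Lambda^2W)\big)\le N^8 .$$
Thus $S\le N^4$. By (10) and Cauchy–Schwarz, the integral in (G3) is at most
$$\sqrt{\Delta\cdot2\eta\sqrt d}+hN^4\le\sqrt2\,\eta+1/N<2\eta .\qquad∎$$

### 5.4 Proof of Theorem 2

**Induction over epochs.** Time $0$ is good by Lemma 5. Suppose $t_\ell$ is good and its snapshot is accurate. The good times in $[t_\ell,t_{\ell+1}]$ form a closed interval. By Lemma 9 and continuity, that interval cannot end before $t_{\ell+1}$. So $t_{\ell+1}$ is good, and it remains to compute an accurate snapshot there.

**Magnitudes.** At a good time, Lemma 3 gives $\|r\|_1\le\|b\|_1+\mu W\le N^{O(1)}$. Also $s_i\ge\mu w_i\ge N^{-11}$. Since $A^\top A\succeq I$, it follows that $\|x\|_2\le N^{O(1)}$ and $N^{-O(1)}I\preceq H\preceq N^{O(1)}I$.

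**Computing a snapshot.** Let $x$ and $H$ be the center and its matrix at the new time. We hold a point $z$ with $\|z-x\|_H=O(\eta)$. This is the previous $\bar x$, by Lemma 6(c), or the point $0$ at time $0$, by Lemma 5.

For any such point,
$$|a_i^\top(z-x)|\le\sqrt{R_i}\,\|z-x\|_H\le2s_i\|z-x\|_H .$$
Therefore $\nabla^2\Phi(z)/\mu$ agrees with $H$ up to a factor $1\pm O(\|z-x\|_H)$. One pass gives $M'\approx_{O(\eta)}H$, by the Fact. Now iterate
$$z\leftarrow z-M'^{-1}\nabla\Phi(z)/\mu .$$
Each gradient takes one pass, because $w_i$ can be computed from row $i$ by (9).

We have $\nabla\Phi(z)/\mu=\bar H(z-x)$, where $\bar H\approx_{O(\eta)}H$ is the average of $\nabla^2\Phi/\mu$ on the segment from $x$ to $z$. So each step multiplies $\|z-x\|_H$ by $O(\eta)$. After $O(L)$ steps the error is at most $N^{-C}$, for any desired constant $C$. Sparsifying $\nabla^2\Phi(z)/\mu$ once more completes an accurate snapshot. By induction, time $1$ is good.

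**Output.** At time $1$ we have $\mu W\le N^{-8}\le\varepsilon/2$. By Lemma 3, the center is within $\varepsilon/2$ of optimal, and $y=2\theta/\pi$ has the stated properties. We compute the center to accuracy $N^{-C}$ as above. This determines $r_i$ and $\theta_i$ to the required precision.

**Passes.** By (11), every epoch except the last has length $\Delta\ge\eta/(2\sqrt d)$ or has $\int S^2\ge\eta\sqrt d$. By Lemma 9, there are $O(L^{16}\sqrt d/\eta)$ epochs. Each takes $O(L)$ passes.

**Memory and precision.** We store the initial weights, $O(KJ)$ snapshots, and $O(1)$ vectors of length $d$. This takes $\zeta dL^{O(1)}$ bits.

The snapshots are rational data with $O(L)$-bit entries. They *define* the weights (9) exactly, and the analysis applies to any sequence of accurate snapshots. So rounding errors do not accumulate from one epoch to the next.

Within an epoch, every computation needs only accuracy $N^{-O(1)}$:

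- Systems in a stored matrix have condition number $N^{O(1)}$. Richardson iteration solves them with $O(d)$ stored numbers.
- The function $\mathcal T$ is evaluated by bisection on $\log T$.
- The per-row integrals in (9)–(11) are one-dimensional. On each piece, their integrands and the derivatives of these integrands are bounded by $2^{L^{O(1)}}$. Riemann sums evaluate them with $L^{O(1)}$ bits.

This proves Theorem 2. ∎

## 6. Applications

We first restate Theorem 2 for sums of hinge functions.

**Corollary 10.** Let $F(x)=c^\top x+\sum_{i=1}^m\max\{0,a_i^\top x-b_i\}$, and let $F^*$ be its minimum over a box $[l,l']^d$. Suppose all data are integers of magnitude at most $U$ and each $a_i$ has at most $\zeta$ nonzero entries. With the resources of Theorem 2, we can find $x$ in the box with $F(x)\le F^*+\varepsilon$.

The final memory also determines, from row $i$, a number $f_i\in[0,1]$ such that
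$$c^\top x'+\sum_if_i(a_i^\top x'-b_i)\ge F^*-\varepsilon\qquad\text{for all $x'$ in the box.} \tag{17}$$

*Proof.* Compute $c'=2c+\sum_ia_i$ in one pass. Consider the regression objective
$$G(x)=\sum_i|a_i^\top x-b_i|+\sum_j\Big(\big|c_j'x_j+|c_j'|U\big|+P|x_j-l|+P|x_j-l'|\Big),$$
where $P=1+mU+\|c'\|_\infty$. The added rows ensure $A^\top A\succeq I$. On the box, $G=2F+\text{const}$. Clipping a point into the box does not increase $G$. So Theorem 2, applied with a polynomially smaller error $\varepsilon'$, gives $x$.

Let $y$ be the dual vector from Theorem 2. At every $x'$, the $y$-weighted sum of all residuals is at least $\min G-\varepsilon'$. For $x'$ in the box, bound the terms of the added rows by their absolute values. This gives
$$2c^\top x'+\sum_{i\le m}(1+y_i)(a_i^\top x'-b_i)\ge2F^*-\varepsilon' .$$
Take $f_i$ to be the computed approximation of $(1+y_i)/2$, clipped to $[0,1]$. ∎

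In particular, consider a feasible linear program $\min\{c^\top x:Ax\le b,\ \|x\|_\infty\le U\}$. Multiply its hinge terms by $\lceil(2dU^2+1)/\varepsilon\rceil$. Corollary 10 then returns a point whose objective error and total constraint violation are both at most $\varepsilon$.

### Proof of Theorem 1

In every case below, $d=O(n)$, $\zeta\le2$, and $m$, $U$ and $1/\varepsilon$ are polynomial in $n$.

**1. Densest subgraph and dense decomposition.** Let $c(S)$ be the weight of the edges inside $S$. The dense decomposition $S_1,S_2,\dots$ is defined inductively. Given $S_{<j}=S_1\cup\dots\cup S_{j-1}$, the block $S_j$ is the maximal set of remaining vertices that maximizes
$$\frac{c(S_{<j}\cup S)-c(S_{<j})}{|S|}.$$
For $v\in S_j$, let $x^*_v$ be this maximum. The blocks are the level sets of $x^*$, and $S_1$ is a densest subgraph.

We use a known characterization [DCS17, HQC22]; see also [NE24, §2]. Split each edge's weight fractionally between its endpoints, and record the resulting vertex loads. Then $x^*$ is the load vector of minimum Euclidean norm.

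Now consider
$$F_0(x)=\tfrac12\|x\|_2^2-\sum_{uv\in E}c_{uv}\min\{x_u,x_v\}=\max_{\text{load vectors }z}\big(\tfrac12\|x\|_2^2-z^\top x\big).$$
At a saddle point of the last expression, $x=z$ and $z$ has minimum norm. So $x^*$ is the minimizer of $F_0$. It lies in $[0,c(V)]^n$.

Write $-\min\{x_u,x_v\}=-x_u+\max\{0,x_u-x_v\}$. On $[0,c(V)]$, replace each $x_v^2/2$ by its piecewise linear interpolant with spacing $n^{-4}$. This changes $F_0$ by at most $n^{-7}/8$. It adds polynomially many hinge terms, which the algorithm generates itself during each pass.

Scale to integer data and apply Corollary 10 with error $n^{-7}/8$. Since $F_0$ is $1$-strongly convex, the result satisfies
$$\|x-x^*\|_2\le n^{-3.5}/\sqrt2<1/(2n^2).$$
Each $x_v^*$ is a fraction with denominator at most $n$. Distinct such fractions differ by at least $1/n^2$. So rounding recovers $x^*$ exactly.

**2. Minimum cut.** Fix $x_s=1$ and $x_t=0$. Minimize $\sum_{(u,v)}c_{uv}\max\{0,x_u-x_v\}$ over the unit box to within $1/2$. The objective is the average capacity of the threshold cuts of $x$. Capacities are integers, so one of these cuts is minimum. One more pass evaluates all of them.

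**3. Minimum-cost flow.** Let $\kappa_e$ be the capacities, $c_e$ the costs, and $b_v$ the required net inflows, all bounded by $U$. Let $\partial\phi$ denote the net inflow vector of a flow $\phi$. Suppose the instance is feasible, with optimal cost $C^*$. Apply Corollary 10 with $\varepsilon=1/2$ to
$$F(x)=-b^\top x+\sum_{e=(u,v)}\kappa_e\max\{0,x_v-x_u-c_e\}$$
on the box $[-P,P]^n$, where $P=10nU(2mU^2+1)$.

Weak duality gives $F^*\ge-C^*$. Put $\phi_e=\kappa_ef_e$. Minimizing the left side of (17) over the box gives
$$c^\top\phi+P\|\partial\phi-b\|_1\le C^*+\tfrac12 .$$
Hence $c^\top\phi\le C^*+\frac12$ and $\|\partial\phi-b\|_1\le1/(10nU)$.

In the last pass we round $\phi$ by cycle cancelling, as is done for matchings in [AJJ+22]. Keep the edges with non-integral flow as a forest. When a new such edge closes a cycle, push flow around the cycle in a direction that does not increase the cost. Stop as soon as some edge becomes integral. Output and discard every integral edge. This preserves $\partial\phi$ and the capacity bounds.

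At the end, take any forest edge and sum the flow balance over one side of its tree. This shows that the edge's flow is within $1/(10nU)$ of an integer. Round each forest edge to that integer.

The resulting flow is integral and respects the capacities. Its total imbalance is below $1$, so it is zero. Its cost is below $C^*+1$, so it is optimal.

The same rounding shows that $\|\partial\phi-b\|_1\le1/(10nU)$ is impossible for an infeasible instance. One extra pass therefore detects infeasibility.

**4. Bipartite matching.** This is a minimum-cost circulation problem on $n+2$ vertices. An integral solution uses at most $n$ of the original edges, so the output fits in memory. ∎

## 7. Limitations

The result is asymptotic. The polylogarithmic factors are large, and we make no claim about running time or practical performance.

We also do not know whether $\sqrt n$ passes are necessary. The lower bound of Guruswami and Onak [GO16] for exact matching in $\tilde O(n)$ space is $\Omega(\log n/\log\log n)$ passes. Reachability, a special case of maximum flow, needs only $n^{1/3+o(1)}$ passes [HLMT26].
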